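\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{A Scaling Algorithm for Weighted Linear Delta-Matroid Parity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The weighted linear delta-matroid parity problem is given by a linear delta-matroid whose ground set is partitioned into $n$ pairs, each with an integer weight of absolute value at most $W$. It asks for a feasible union of pairs of maximum weight. The unweighted problem [Geelen, Iwata and Murota 2003] and the weighted problem for matroids [Iwata and Kobayashi 2017] are both solvable in polynomial time. For their common generalization, the best algorithm known to us is randomized and pseudo-polynomial [Koana and Wahlstr\"om 2025].

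We give a deterministic polynomial-time algorithm. It is a scaling algorithm and uses $\tilde O(n^9(n+\log W))$ field operations. As consequences, weighted linear delta-matroid intersection and weighted matching under a projected linear delta-matroid constraint are solvable in deterministic polynomial time, over finite fields and over the rationals. The proof uses no earlier parity algorithm, so it also gives a short proof that weighted linear matroid parity is in $\mathsf{P}$.
\end{abstract}

\section{Introduction}
Let $A$ be an alternating matrix (skew-symmetric with zero diagonal) over a field $\F$, indexed by a set $V$, and let $X_0\subseteq V$. A set $X\subseteq V$ is \emph{feasible} if the principal submatrix $A[X\sd X_0]$ is nonsingular, where the empty matrix counts as nonsingular. The feasible sets form a \emph{linear delta-matroid} \cite{bouchet}. Let $V$ be partitioned into $n$ pairs, called \emph{lines}, and let line $i$ have an integer weight $w_i$ with $|w_i|\le W$. For $S\subseteq[n]$, write $V(S)$ for the union of the lines in $S$, and call $S$ a \emph{parity set} if $V(S)$ is feasible. The \emph{weighted linear delta-matroid parity problem} is to find a parity set of maximum weight, or to report that there is none. It contains weighted matching, weighted linear matroid intersection and weighted linear matroid parity.

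Without weights, Lov\'asz \cite{lovasz} solved the parity problem for linear matroids; see \cite{cll,hamada} for later algorithms. Geelen, Iwata and Murota \cite{gim} extended his result to linear delta-matroids. With weights, the matroid case long had only randomized pseudo-polynomial algorithms \cite{cgm,cll}, until Iwata and Kobayashi \cite{ik} solved it with $O(\rho^3n)$ operations for matroids of rank $\rho$. For delta-matroids, even unit weights are not covered by \cite{gim}, because feasible sets may differ in size. Kakimura and Takamatsu \cite{kt} studied maximum cardinality matching under a projected linear delta-matroid constraint. They solved it for generic matrices and for certain bipartite instances, and left the general case open. Koana and Wahlstr\"om \cite{kw} then gave a randomized algebraic algorithm whose running time is polynomial in $n$ and $W$. To our knowledge, no algorithm polynomial in $n$ and $\log W$ was known, and no deterministic polynomial-time algorithm was known even for unit weights.

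Our main result removes both restrictions. Throughout, $\tilde O$ hides factors polylogarithmic in $n$.

\begin{theorem}\label{main}
Over any finite field, the weighted linear delta-matroid parity problem can be solved deterministically with $\tilde O(n^9(n+\log W))$ field operations.
\end{theorem}

A \emph{projected} linear delta-matroid on $V$ consists of the sets $X\cap V$, where $X$ ranges over the feasible sets of a linear delta-matroid on a superset of $V$.

\begin{corollary}\label{apps}
Over finite fields and over $\mathbb{Q}$, the following problems have deterministic polynomial-time algorithms, with a number of arithmetic operations bounded independently of the weights.
\begin{enumerate}
\item Weighted linear delta-matroid parity.
\item Finding a common feasible set of maximum weight in two linear delta-matroids.
\item Finding a monomial of maximum weight in $\Pf\big(C+\sum_i x_i(c_id_i^\tr-d_ic_i^\tr)\big)$, given an alternating matrix $C$ of even order, vectors $c_i,d_i$, and weights on the variables $x_i$.
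\item Finding a maximum weight matching of a graph whose set of covered vertices is feasible in a given projected linear delta-matroid.
\end{enumerate}
\end{corollary}

The case $C=0$ of item 3 is weighted linear matroid parity. In that case the algorithm of \cite{ik} is faster than ours, and our contribution is only a short proof.

\subsection{Technical overview}
We use weight scaling, as in the algorithm of Duan, He and Zhang for $f$-factors \cite{dhz}, which builds on the matching algorithm of Duan, Pettie and Su \cite{dps}. The obstacle to scaling in non-bipartite problems is the family of blossoms inherited from the previous scale, whose duals double at every scale. These papers keep the total dual value of the large blossoms bounded independently of $W$, so that those blossoms can be dissolved at a bounded cost. Our algorithm has an analogous step for matrices, where the cost of dissolving a blossom is paid in the degrees of the entries. Like \cite{dhz}, we also work with a blown-up instance that has auxiliary indices. Their counting argument for simple graphs is not needed here.

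We encode the input as a polynomial $f(x)=\Pf M(x)$, with one variable $x_i$ for each line and with coefficients in $\F(t)$. The bits of the weights that have been read so far are stored as powers of $t$. Reading one more bit $\beta_i$ of every weight is the substitution $t\to t^2$, $x_i\to t^{\beta_i}x_i$. The unread bits add less than $n$ to the weight of any set, so only the top $n$ powers of $t$ in $f$ still matter. The task is to replace $M$, after every scale, by a matrix of polynomially bounded degree whose Pfaffian has the same top part. Simply truncating the entries of $M$ fails, since the terms of the Pfaffian can cancel.

We first shift the variables by constants until a short list of polynomials has locally maximal degrees at the origin. Local search of this kind is due to Geelen \cite{geelen} and to Geelen and Iwata \cite{gi} in unweighted settings. We then choose a basis $u_i,v_i$ of each line. In these bases the inverse of $M$ has three blocks: $Q$ between the $u$'s, $J$ between the $u$'s and the $v$'s, and $H$ between the $v$'s. The coefficients of $f(x)/f(0)$ are sub-Pfaffians of this block matrix.

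\subparagraph*{Without blossoms}
Suppose that $H=0$. Then the coefficients are the principal minors of $J$. The entries of $J$ are logarithmic derivatives, and local maximality forces their degrees to be at most $0$. So we may keep just the top $n$ terms of each entry.

\subparagraph*{With blossoms}
In general $H$ and $Q$ contain entries of large degree whose contributions cancel. We take a maximum spanning tree on the lines for the weights $\deg H_{ik}$. The components of its level sets are our blossoms, and the gaps between levels are their duals. A similar description of blossoms in graphs appears in \cite{cgs}, and matching duals are used to bound Pfaffian degrees in \cite{murota,ik}.

Two derivative identities show that a dominance condition holds at a local maximum. We then write every coefficient of $f(x)/f(0)$ as an integer polynomial in the numbers $t^{-z(B)}$, where $z(B)$ is the dual of blossom $B$, and in normalized matrix entries, which have degree at most $0$ by dominance. Hence we may truncate these entries and also lower every dual to at most $n$. The total dual value is now at most $n^2$, whatever $W$ is. Dissolving all blossoms leaves a plain matrix of degree $O(n^2)$, and the next scale starts from that matrix alone.

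\subsection{Structure of the paper}
Section~\ref{sec:prelim} introduces instances, blossoms and the local search. Section~\ref{sec:algo} presents the scaling algorithm and proves it correct, and Section~\ref{sec:time} bounds its running time.

\section{Preliminaries}\label{sec:prelim}
We assume that $n\ge2$ and $|\F|>2n^2$. A smaller field is replaced by an extension of degree $O(\log n)$, found by exhaustive search; this does not change the feasible sets. We assume that $|X_0|$ is even, as otherwise there is no parity set. We also assume that $w\ge0$. Indeed, if $w_i<0$, we replace $X_0$ by $X_0\sd V(\{i\})$ and $w_i$ by $-w_i$. This turns each parity set $S$ into $S\sd\{i\}$ and changes all their weights by the same amount.

\paragraph*{Notations}
Let $K=\F(t)$. The degree of an element of $K$ is the degree of its numerator minus that of its denominator, and $\deg0=-\infty$. An element is \textbf{proper} if its degree is at most $0$. The proper elements form a ring, in which those of degree at most $-n$ form an ideal. A Laurent polynomial in $t$ has \textbf{width} at most $d$ if all its exponents lie in $[-d,d]$. We use the same term for matrices and for polynomials in $x$ whose entries or coefficients have this property.

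For $\phi\in K[x_1,\dots,x_n]$, let $\deg\phi$ be the largest degree of a coefficient of $\phi$. If $\phi\ne0$, its \textbf{leading part} is the polynomial in $\F[x]$ that multiplies $t^{\deg\phi}$ when $\phi$ is expanded in powers of $t^{-1}$. Leading parts multiply, so $\deg(\phi\psi)=\deg\phi+\deg\psi$, and $\deg$ extends to quotients of polynomials. Write $\partial_j$ for $\partial/\partial x_j$. For all rational functions $\phi,\psi$ we have
\begin{equation}\label{eq:deg}
\deg(\phi+\psi)\le\max\{\deg\phi,\deg\psi\},\qquad \deg\partial_j\phi\le\deg\phi .
\end{equation}
The second inequality is clear for polynomials and follows in general from the quotient rule. For a nonzero polynomial $\phi$ and $\gamma\in\F^n$ we have $\deg\phi(\gamma)\le\deg\phi$, with equality exactly when the leading part does not vanish at $\gamma$. For $R\subseteq[n]$, the \textbf{restriction} of $\phi$ to $R$ is obtained by setting $x_j=0$ for all $j\notin R$. Its degree is denoted by $\deg_R\phi$.

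\paragraph*{Pfaffians}
For an alternating bilinear form $G$, let $\Pf_G(c_1,\dots,c_{2k})$ be the Pfaffian of the matrix $(G(c_i,c_j))$. It is multilinear and alternating in its arguments. In $\Pf_G(c_i,d_i:i\in S)$ the vectors are listed pair by pair. A nonsingular alternating matrix $M$ has the \textbf{inverse form} $G(c,d)=d^\tr M^{-1}c$, which is alternating. The following identity is standard.

\begin{lemma}\label{wick}
Let $G$ be the inverse form of $M$. For any vectors $c_i,d_i$,
$$\Pf\Big(M+\sum_i x_i(c_id_i^\tr-d_ic_i^\tr)\Big)=\Pf M\cdot\sum_S\Pf_G(c_i,d_i:i\in S)\,x^S,\qquad\text{where }x^S=\prod_{i\in S}x_i.$$
\end{lemma}
\begin{proof}
By the expansion of the Pfaffian of a sum, the left side is multilinear in $x$. Its coefficient of $x^S$ is a signed sum of the maximal minors of the matrix with columns $c_i,d_i$ ($i\in S$), each multiplied by the complementary sub-Pfaffian of $M$. So on both sides this coefficient is multilinear and alternating in these $2|S|$ vectors.

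For nonsingular $P$, both sides are multiplied by $\det P$ if we replace $M$ by $PMP^\tr$ and every vector $c$ by $Pc$. Hence we may assume that $M$ is a direct sum of blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and that the vectors are distinct unit vectors. Both coefficients vanish unless the vectors make up whole blocks, and both equal $1$ if the vectors are listed block by block.
\end{proof}

\paragraph*{Blowup matrices}
An \textbf{instance} is a nonsingular alternating matrix $M$ of order at most $4n$, whose entries are Laurent polynomials in $t$, together with $2n$ distinct marked indices $a_1,b_1,\dots,a_n,b_n$. We identify an index with its unit vector and put
$$M(x)=M+\sum_{i=1}^n x_i(a_ib_i^\tr-b_ia_i^\tr),\qquad f(x)=\Pf M(x)=\sum_{S\subseteq[n]}f_S\,x^S .$$
Up to sign, $f_S$ is the Pfaffian of $M$ with the indices $a_i,b_i$ ($i\in S$) deleted. For $\omega\in[0,1]^n$, the \textbf{value} of the instance is
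$$\val(M,\omega)=\max_{S\subseteq[n]}\big(\deg f_S+\omega(S)\big),\qquad\text{where }\omega(S)=\sum_{i\in S}\omega_i .$$

The \textbf{blowup matrix} $C$ of the input is obtained from $A$ as follows.
\begin{itemize}
\item For each $\nu\in V\setminus X_0$, add an auxiliary index $\nu'$ whose only nonzero entries are $C_{\nu\nu'}=1$ and $C_{\nu'\nu}=-1$. The \textbf{port} of $\nu$ is $\nu'$.
\item For each $\nu\in X_0$, the port of $\nu$ is $\nu$ itself.
\end{itemize}
The order of $C$ is $4n-|X_0|$, which is even. Let $a_i,b_i$ be the ports of the two elements of line $i$. Let $\Sigma$ be a nonsingular alternating matrix over $\F$ of the same order, and put $M_0=C+t^{-n-1}\Sigma$.

\begin{lemma}\label{blowup}
$M_0$ is an instance. For $\omega\in[0,1]^n$, the value $\val(M_0,\omega)$ is the maximum of $\omega(S)$ over all parity sets $S$ if a parity set exists, and it is negative otherwise.
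\end{lemma}
\begin{proof}
The lowest power of $t$ in $\Pf M_0$ has coefficient $\Pf\Sigma\ne0$, so $M_0$ is nonsingular. Delete the ports of $V(S)$ from $C$. In the Pfaffian of the remaining matrix, every remaining auxiliary index $\nu'$ must be paired with $\nu$. The indices left after that are exactly those of $V(S)\sd X_0$. So $f_S$ equals $\pm\Pf A[V(S)\sd X_0]$ plus terms of degree at most $-n-1$. Hence $\deg f_S+\omega(S)$ equals $\omega(S)\ge0$ for a parity set, and is at most $-1$ for any other set.
\end{proof}

A \textbf{shift} replaces $M$ by $M(\gamma)$, for some $\gamma\in\F^n$ with $f(\gamma)\neq0$. It does not increase the width.

\begin{lemma}\label{shift}
A shift does not change $\val(M,\omega)$ for any $\omega\in[0,1]^n$.
\end{lemma}
\begin{proof}
The new polynomial is $f(x+\gamma)$. Its coefficient of $x^S$ is an $\F$-linear combination of the $f_{S'}$ with $S'\supseteq S$, and these sets satisfy $\omega(S)\le\omega(S')$. So the value does not increase. Shifting back by $-\gamma$ shows that it does not decrease.
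\end{proof}

\paragraph*{Potentials}
For the rest of this section, $M$ is an instance of width at most $7n^2$. Let $G$ be its inverse form, and put $g=\Pf M$ and $\Lambda=14n^3$. A \textbf{root} is a vector $r$ of width at most $7n^2$ such that the linear function $p(d)=G(r,d)$ satisfies $p(a_i)\ne0$ for all $i$. For example, $r=M\mathbf 1$ is a root, since it gives $p(a_i)=1$. Given a root, define
$$p_i=p(a_i),\qquad u_i=a_i/p_i,\qquad v_i=p_i\,b_i-p(b_i)\,a_i .$$
Then
\begin{equation}\label{eq:uv}
u_i\wedge v_i=a_i\wedge b_i,\qquad p(u_i)=1,\qquad p(v_i)=0 .
\end{equation}
For $i,k\in[n]$ put
$$Q_{ik}=G(u_i,u_k),\qquad J_{ik}=G(u_i,v_k),\qquad H_{ik}=G(v_i,v_k).$$
By Lemma~\ref{wick} and \eqref{eq:uv},
\begin{equation}\label{eq:coef}
f_S=g\cdot\Pf_G(u_i,v_i:i\in S).
\end{equation}

If we replace $M$ by $M(x)$ and keep $r$ fixed, these quantities become rational functions of $x$. We denote them by $G_x$, $p_i(x)$, $H_{ik}(x)$ and so on. The \textbf{watched polynomials} are
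$$f(x),\qquad f(x)\,p_i(x)\quad(i\in[n]),\qquad f(x)^3H_{ik}(x)\quad(i<k).$$

\begin{lemma}\label{size}
The functions $f(x)$ and $f(x)p_i(x)$ are multilinear polynomials of width at most $\Lambda$. Each $f(x)^3H_{ik}(x)$ is a polynomial of width at most $3\Lambda$ that is at most cubic in each $x_j$. Moreover, $\deg Q_{ik}\le4\Lambda$.
\end{lemma}
\begin{proof}
Each variable $x_j$ occurs in just one entry of $M(x)$ above the diagonal. So $f$ is multilinear, and its width is at most $2n\cdot7n^2=\Lambda$. Up to sign, the off-diagonal entries of $f(x)M(x)^{-1}$ are the Pfaffians of $M(x)$ with two indices deleted. Hence $f(x)G_x(c,d)$ is multilinear of width at most $\Lambda$ whenever $d$ is a unit vector and $c$ is a unit vector or $r$. The function $H_{ik}(x)$ is a signed sum of products of three such values $G_x(c,d)$. Finally, $Q_{ik}=g\cdot gG(a_i,a_k)/(gp_i\cdot gp_k)$, and each of these four factors has width at most $\Lambda$.
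\end{proof}

\paragraph*{Blossoms}
Give the complete graph on $[n]$ the edge weights
$$\hat h_{ik}=\max\{\deg(g^3H_{ik}),\,-7\Lambda\},\qquad h_{ik}=\hat h_{ik}-3\deg g .$$
Let $T$ be the edge set of a maximum spanning tree for $h$, or equivalently for $\hat h$, and let $y=\min_{e\in T}h_e$. By Lemma~\ref{size}, every edge $e=ij$ of $T$ satisfies
\begin{equation}\label{eq:real}
h_e=\deg H_{ij}\quad\text{if }H_{ij}\ne0,\qquad\qquad h_e=y\le-4\Lambda\quad\text{if }H_{ij}=0 .
\end{equation}
The \textbf{nodes} are the $n$ lines, the $n-1$ edges of $T$, and one extra node $*$.

\begin{defn}[Blossom]
For an integer $\theta>y$, consider the components with at least one edge of the forest $\{e\in T:h_e\ge\theta\}$. The set of lines and edges of such a component is a \textbf{blossom}. The set of all blossoms is $\Omega$. The \textbf{dual} $z(B)$ is the number of integers $\theta>y$ for which $B$ arises in this way.
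\end{defn}

The family $\Omega$ is laminar and has fewer than $n$ members. Each blossom is a subtree of $T$, so it has an odd number of nodes, and no blossom contains $*$. For a node $\alpha\in T\cup\{*\}$, and for any two distinct nodes $\alpha,\alpha'$, define respectively
\begin{equation}\label{eq:yz}
yz(\alpha)=y+\sum_{B\ni\alpha}z(B),\qquad yz(\alpha,\alpha')=y+\sum_{B\ni\alpha,\alpha'}z(B).
\end{equation}
Thus $yz(e)=h_e$ for $e\in T$, and $yz(*)=yz(*,\alpha')=y$. If neither node is $*$, then $yz(\alpha,\alpha')$ is the least weight $h_e$ in the smallest subtree of $T$ that contains both nodes.

\paragraph*{Dominance}
Each line $i$ already has a vector $v_i$. We attach vectors to the other nodes by
\begin{equation}\label{eq:nodes}
u_*=u_1,\qquad u_e=u_i-u_j\quad(e=ij\in T,\ i<j),\qquad v_\alpha=t^{yz(\alpha)}u_\alpha\quad(\alpha\in T\cup\{*\}).
\end{equation}
The \textbf{normalized matrix} $N$ is the alternating matrix on the nodes with entries
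\begin{equation}\label{eq:N}
N_{\alpha\alpha'}=t^{-yz(\alpha,\alpha')}\,G(v_\alpha,v_{\alpha'}).
\end{equation}

\begin{defn}[Dominance]
A pair of distinct nodes $\alpha,\alpha'$ is \textbf{violated} if $\deg G(v_\alpha,v_{\alpha'})>yz(\alpha,\alpha')$. \textbf{Dominance} holds if no pair is violated, that is, if all entries of $N$ are proper.
\end{defn}

\subsection{Local search}
Algorithm~\ref{search} shifts the instance until dominance holds. The \textbf{support} of a node is $\{i\}$ for a line $i$, it is $\{i,j\}$ for an edge $ij$, and it is $\{1\}$ for $*$.

\begin{algorithm}[ht]
\caption{$\textsf{Search}(M)$}\label{search}
$r\leftarrow M\mathbf 1$; the vector $r$ stays fixed from now on\;
compute $T,\Omega,y,z,N$\;
\While{some pair of nodes $\alpha,\alpha'$ is violated}{
let $R$ be the union of the supports of $\alpha$ and $\alpha'$, so that $|R|\le4$\;
find $\gamma\in\F^n$, zero outside $R$, with $\deg\phi(\gamma)=\deg_R\phi$ for every watched polynomial $\phi$\;
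$M\leftarrow M(\gamma)$, and recompute $T,\Omega,y,z,N$\;
}
\Return $M,T,\Omega,z,N$\;
\end{algorithm}

\begin{lemma}\label{step}
In each pass of the loop the vector $\gamma$ exists, and afterwards $M$ is an instance with root $r$. The initialization takes $\tilde O(n^6)$ field operations, and each pass takes $\tilde O(n^5)$.
\end{lemma}
\begin{proof}
Consider the leading parts of the nonzero restrictions to $R$ of the watched polynomials. In any one variable, their degrees add up to at most $1+n+3\binom n2\le2n^2$. So at most $2n^2$ values of that variable make one of them vanish identically. We fix the coordinates of $\gamma$ one at a time, trying $2n^2+1$ values for each, which takes $O(n^4)$ operations. Since $\deg\phi(\gamma)=\deg_R\phi\ge\deg\phi(0)$, the values $g$ and $gp_i$ remain nonzero.

All elements of $K$ that occur have numerators and denominators of degree $O(n^3)$. An arithmetic operation on them costs $\tilde O(n^3)$ field operations \cite{gg}. Initially we compute $g$, $M^{-1}$ and $M^{-1}r$ by elimination with $2\times2$ pivots. This takes $O(n^3)$ operations in $K$, and the intermediate entries are ratios of sub-Pfaffians or of minors.

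Apply Lemma~\ref{wick} to $M$ and to $M(x)$ with one additional pair $(c,d)$, and compare the coefficients of its variable. This gives
$$f(x)\,G_x(c,d)=g\sum_S\Pf_G(c,d,\,a_i,b_i:i\in S)\,x^S .$$
After restriction to $R$ there are at most $16$ terms, with Pfaffians of order at most $10$. So $O(n^2)$ operations in $K$ give the restrictions of all watched polynomials, and then the new $g$, $M^{-1}$ and $M^{-1}r$. Another $O(n^2)$ operations give $Q,J,H$ and $N$. The work on the tree is of lower order.
\end{proof}

\section{The Scaling Algorithm}\label{sec:algo}
Once dominance holds, Algorithm~\ref{dissolve} lowers every blossom dual to at most $n$ and truncates the normalized matrix. It then dissolves all blossoms by multiplying their duals back into the entries.

\begin{algorithm}[ht]
\caption{$\textsf{Dissolve}(T,\Omega,z,N)$}\label{dissolve}
\tcc{bound the duals and the precision}
$y'\leftarrow0$, and $z'(B)\leftarrow\min\{z(B),n\}$ for $B\in\Omega$; define $yz'$ from $y',z'$ as in \eqref{eq:yz}\;
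obtain $N'$ by expanding each entry of $N$ in powers of $t^{-1}$ and dropping the terms of degree at most $-n$\;
\tcc{blossom dissolution}
on a space with a basis $(v'_\alpha)$ indexed by the nodes, define the alternating form $G'$ by $G'(v'_\alpha,v'_{\alpha'})=t^{yz'(\alpha,\alpha')}N'_{\alpha\alpha'}$\;
define $u'_1,\dots,u'_n$ by $u'_1=v'_*$ and $u'_i-u'_j=t^{-yz'(e)}v'_e$ for $e=ij\in T$, $i<j$\;
let $\Gamma$ be the matrix of $G'$ on the vectors $u'_1,v'_1,\dots,u'_n,v'_n$\;
\Return $M'=\left(\begin{smallmatrix}0&I\\-I&-\Gamma\end{smallmatrix}\right)$, with marked indices $a_i=2i-1$ and $b_i=2i$\;
\end{algorithm}

Algorithm~\ref{scaling} computes only the optimum weight. To recover a solution from it, we use the weights $\bar w_i=2^nw_i+2^{i-1}$. A parity set $S$ that is optimal for $\bar w$ is optimal for $w$, and the last $n$ bits of $\bar w(S)$ form the incidence vector of $S$. With $L=n+\lceil\log_2(W+1)\rceil$ we have $0\le\bar w_i<2^L$. The vector $\omega\in[0,1)^n$ holds the unread bits of the weights, and the integer $\sigma$ holds the part of the optimum that has been removed from the instance.

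\begin{algorithm}[ht]
\caption{$\textsf{Scaling}(A,X_0,w)$}\label{scaling}
$M\leftarrow M_0$, $\omega\leftarrow\bar w/2^L$, $\sigma\leftarrow0$\;
\For{$s=1,\dots,L$}{
\tcc{scaling}
$\beta_i\leftarrow\lfloor2\omega_i\rfloor$ and $\omega_i\leftarrow2\omega_i-\beta_i$ for all $i$\;
substitute $t^2$ for $t$ in $M$, then multiply row and column $a_i$ by $t^{-\beta_i}$ for all $i$\;
$\sigma\leftarrow2\sigma+\sum_i\beta_i$\;
\tcc{restoring dominance}
$(M,T,\Omega,z,N)\leftarrow\textsf{Search}(M)$\;
\tcc{blossom dissolution}
$\sigma\leftarrow\sigma+\deg\Pf M$\;
$M\leftarrow\textsf{Dissolve}(T,\Omega,z,N)$\;
}
if $\sigma<0$, report that there is no parity set; otherwise return the set given by the last $n$ bits of $\sigma$\;
\end{algorithm}

\subsection{Correctness}
The first lemma is where the blossom inequality is used. We state it for arbitrary forms and duals, since we apply it both before and after dissolution.

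\begin{lemma}\label{expand}
Fix a spanning tree $T$ on $[n]$, a family $\Omega$ of subtrees of $T$, and a set $S\subseteq[n]$. There is a polynomial $\Pi_S$ with integer coefficients and with the following property. Take any alternating form $G$ over $K$, any vectors $u_i,v_i$, any integer $y$, and any integers $z(B)$ for $B\in\Omega$. Define $N$ by \eqref{eq:yz}--\eqref{eq:N}. Then
$$\Pf_G(u_i,v_i:i\in S)=\Pi_S\big(N,\ (t^{-z(B)})_{B\in\Omega}\big).$$
\end{lemma}
\begin{proof}
First treat $u_1,\dots,u_n$ as a basis of a free abelian group. The vectors $u_\alpha$ with $\alpha\in T\cup\{*\}$ form another basis. So
$$\bigwedge_{i\in S}u_i=\sum_{Y\subseteq T\cup\{*\},\ |Y|=|S|}c_Y\bigwedge_{\alpha\in Y}u_\alpha$$
with integers $c_Y$ that depend only on $T$ and $S$. We claim that
\begin{equation}\label{eq:count}
c_Y\ne0\quad\Longrightarrow\quad|S\cap B|\le|Y\cap B|+1\quad\text{for all }B\in\Omega .
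\end{equation}
This is clear if $S\cap B$ is empty. Otherwise fix $j\in S\cap B$. The wedge product does not change if we replace $u_i$ by $u_i-u_j$ for every other $i\in S\cap B$. Since $B$ is a subtree, these $|S\cap B|-1$ differences lie in the span of the vectors $u_e$ with $e\in T\cap B$. Hence every nonzero term has at least that many factors from $B$, which proves \eqref{eq:count}.

As $\Pf_G$ is multilinear and alternating,
$$\Pf_G(u_i,v_i:i\in S)=\sum_Y\pm c_Y\,t^{-\sum_{\alpha\in Y}yz(\alpha)}\,\Pf_G(v_\alpha:\alpha\in S\cup Y).$$
Expand the last Pfaffian over the perfect matchings $\pi$ of the node set $S\cup Y$. Let $\pi_B$ be the number of pairs of $\pi$ that lie inside $B$. Since $\pi$ has exactly $|Y|$ pairs, the powers of $t^y$ cancel. The term for $Y$ and $\pi$ is therefore
$$\pm c_Y\prod_{\{\alpha,\alpha'\}\in\pi}N_{\alpha\alpha'}\ \prod_{B\in\Omega}\big(t^{-z(B)}\big)^{|Y\cap B|-\pi_B},$$
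with a sign that depends only on $S$, $Y$ and $\pi$. If $c_Y\neq0$, then \eqref{eq:count} gives
$$\pi_B\le\left\lfloor\frac{|S\cap B|+|Y\cap B|}{2}\right\rfloor\le|Y\cap B| .$$
So all exponents are non-negative, and the sum of these terms is the required polynomial.
\end{proof}

\begin{lemma}\label{diss}
Suppose that dominance holds for $M$, and let $M'$ be the output of \textsf{Dissolve}. Then:
\begin{enumerate}
\item $M'$ is an instance of width at most $3n^2$;
\item $\val(M',0)=0$;
\item $\val(M,\omega)=\deg\Pf M+\val(M',\omega)$ for every $\omega\in[0,1]^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The new duals add up to at most $n^2$, so all values of $yz'$ lie in $[0,n^2]$. The entries of $N'$ have exponents in $(-n,0]$. Each $u'_i$ is a signed sum of vectors $t^{-yz'(\alpha)}v'_\alpha$. So the exponents in $\Gamma$ lie in $[-2n^2-n,\,n^2]$. The matrix $M'$ has order $4n$ and Pfaffian $\pm1$. This proves the first claim.

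The inverse of $M'$ is $\left(\begin{smallmatrix}-\Gamma&-I\\I&0\end{smallmatrix}\right)$, so its inverse form has the matrix $\Gamma$ on the marked indices. Put
$$\lambda_S=\Pi_S\big(N,(t^{-z(B)})_B\big),\qquad\lambda'_S=\Pi_S\big(N',(t^{-z'(B)})_B\big).$$
By \eqref{eq:coef} and Lemma~\ref{expand}, $\lambda_S$ is the coefficient of $x^S$ in $\Pf M(x)/\Pf M$. The primed objects satisfy \eqref{eq:yz}--\eqref{eq:N} by construction. So by Lemmas~\ref{wick} and~\ref{expand}, $\lambda'_S$ is the coefficient of $x^S$ in $\Pf M'(x)/\Pf M'$.

By dominance, all arguments of $\Pi_S$ are proper, and corresponding arguments differ by elements of degree at most $-n$. Therefore
$$\deg\lambda'_S\le0,\qquad\deg(\lambda_S-\lambda'_S)\le-n,\qquad\lambda_\emptyset=\lambda'_\emptyset=1 .$$
The second claim follows.

For the third claim we must show that $\max_S(\deg\lambda_S+\omega(S))=\max_S(\deg\lambda'_S+\omega(S))$. Both maxima are at least $0$, because of the empty set. If $\deg\lambda_S+\omega(S)>0$, then $\deg\lambda_S>-n$, and hence $\deg\lambda'_S=\deg\lambda_S$. The same holds with $\lambda$ and $\lambda'$ exchanged. So the maxima are equal.
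\end{proof}

\begin{lemma}\label{correct}
Every call to \textsf{Search} in Algorithm~\ref{scaling} receives an instance of width at most $7n^2$. If these calls terminate, then the output of the algorithm is correct.
\end{lemma}
\begin{proof}
An iteration starts with an instance of width at most $3n^2$, by the definition of $M_0$ or by Lemma~\ref{diss}. The scaling step keeps it nonsingular and raises the width to at most $6n^2+2\le7n^2$.

We show that after $s$ iterations
\begin{equation}\label{eq:inv}
\sigma+\val(M,\omega)=2^s\val(M_0,\bar w/2^L).
\end{equation}
This holds for $s=0$. The scaling step replaces $f_S(t)$ by $t^{-\sum_{i\notin S}\beta_i}f_S(t^2)$, and it replaces $\omega(S)$ by $2\omega(S)-\sum_{i\in S}\beta_i$. So the new value is twice the old value minus $\sum_i\beta_i$, and the left side of \eqref{eq:inv} doubles. \textsf{Search} does not change the left side, by Lemma~\ref{shift}. Neither does the dissolution step, by Lemma~\ref{diss}(3).

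After $L$ iterations we have $\omega=0$, so $\val(M,\omega)=0$ by Lemma~\ref{diss}(2). By \eqref{eq:inv} and Lemma~\ref{blowup}, $\sigma$ is negative if there is no parity set. Otherwise it is the maximum of $\bar w(S)$ over all parity sets.
\end{proof}

\section{Running Time Analysis}\label{sec:time}
What remains is to bound the length of the local search. We state this bound first and derive the main results from it.

\begin{lemma}\label{bottleneck}
On an instance of width at most $7n^2$, \textsf{Search} stops after $O(n^4)$ passes.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{step} and~\ref{bottleneck}, a call to \textsf{Search} takes $\tilde O(n^9)$ field operations. \textsf{Dissolve} expands $O(n^2)$ rational functions to $n$ terms, and it forms $\Gamma$ with $O(n^3)$ additions of Laurent polynomials of width $O(n^2)$. This takes $\tilde O(n^5)$ operations. There are $L=O(n+\log W)$ iterations, and the output is correct by Lemma~\ref{correct}.
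\end{proof}

\begin{proof}[Proof of Corollary~\ref{apps}]
(1) Given $w\in\mathbb{Q}^n$, the algorithm of Frank and Tardos \cite{ft} finds in strongly polynomial time an integer vector $w'$ with $O(n^3)$-bit entries such that $w\cdot b$ and $w'\cdot b$ have the same sign for all $b\in\{0,\pm1\}^n$. We apply Theorem~\ref{main} to $w'$.

Over $\mathbb{Q}$ we work modulo primes, as in \cite{ik}. Scale $A$ to have integer entries of absolute value at most $U$, where $U\ge1$. The Pfaffian belonging to an optimal parity set is a nonzero integer of absolute value at most $(2nU)^n$. So it is nonzero modulo one of the first $\lceil n\log_2(2nU)\rceil+1$ primes. Conversely, a parity set modulo a prime is a parity set over $\mathbb{Q}$. We solve the problem for each of these primes and keep the best answer.

(2) Take the direct sum of the two delta-matroids, and let the two copies of each element form a line.

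(3) Let $D$ be the matrix with columns $c_i,d_i$, and let $D_S$ consist of the columns with $i\in S$. The coefficient of $x^S$ is $\pm\Pf\left(\begin{smallmatrix}C&D_S\\-D_S^\tr&0\end{smallmatrix}\right)$. For nonsingular $C$ this follows from Lemma~\ref{wick} by taking the Schur complement. It then holds for all $C$, as both sides are polynomials in the entries. Take $A=\left(\begin{smallmatrix}C&D\\-D^\tr&0\end{smallmatrix}\right)$ and $X_0=\emptyset$, and let the indices of $c_i,d_i$ form a line of weight $w_i$. Pair the indices of $C$ into further lines of weight $1+\sum_i|w_i|$. An optimal parity set contains all the further lines whenever some parity set does, and its other lines then give an optimal monomial.

(4) Let the delta-matroid be the projection to $V$ of a linear one on $V\cup Z$. If $|X_0|$ is odd, add to both $Z$ and $X_0$ a new element with a zero row and column. This does not change the projection, and now all feasible sets have even size. Add to the graph a complete graph on $Z$ with edges of weight $0$. A matching of the original graph covers a set of the projection exactly when it extends, by edges inside $Z$, to a matching that covers a feasible set. Apply (3) to the blowup matrix $C$, with one pair of vectors for each edge, namely the ports of its ends. As in the proof of Lemma~\ref{blowup}, the monomials correspond to the matchings that cover feasible sets.
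\end{proof}

We now prove Lemma~\ref{bottleneck}.

\subsection{Basic tools}
In this subsection only, $G,p,u_i,v_i,Q,J,H$ denote the rational functions of $x$ defined by $M(x)$ and the fixed root $r$. The indices $i,j,k,l$ need not be distinct.

\begin{lemma}\label{deriv}
For all $i,j,k\in[n]$,
\begin{align}
\partial_jp_i&=-J_{ij}\,p_i,\label{eq:dp}\\
\partial_jJ_{ik}&=H_{kj}(Q_{ik}-Q_{ij})+J_{ij}J_{ik}-J_{kj}J_{ik}-J_{jk}J_{ij},\label{eq:dJ}\\
\partial_jH_{ik}&=H_{ij}(J_{ik}-J_{jk})-H_{kj}(J_{ki}-J_{ji})-(J_{ij}+J_{kj})H_{ik}.\label{eq:dH}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:uv} we have $\partial_jM(x)=u_jv_j^\tr-v_ju_j^\tr$. The derivative of $M(x)^{-1}$ is $-M(x)^{-1}(\partial_jM(x))M(x)^{-1}$. So the derivative of the form $G$ is the form
$$(\partial_jG)(c,d)=G(c,v_j)G(d,u_j)-G(c,u_j)G(d,v_j).$$
Take $c=r$ and use \eqref{eq:uv}. This gives $\partial_jp(d)=-G(d,v_j)$ for every vector $d$ that does not depend on $x$, and \eqref{eq:dp} follows. Consequently
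$$\partial_ju_i=J_{ij}u_i,\qquad\partial_jv_i=G(b_i,v_j)\,a_i-G(a_i,v_j)\,b_i=H_{ij}u_i-J_{ij}v_i .$$
The last equality holds because the middle expression depends on $a_i,b_i$ only through $a_i\wedge b_i=u_i\wedge v_i$. We now differentiate the first argument, the second argument and the form in turn:
\begin{align*}
\partial_jJ_{ik}&=J_{ij}J_{ik}+(H_{kj}Q_{ik}-J_{kj}J_{ik})+(-J_{ij}J_{jk}-Q_{ij}H_{kj}),\\
\partial_jH_{ik}&=(H_{ij}J_{ik}-J_{ij}H_{ik})+(-H_{kj}J_{ki}-J_{kj}H_{ik})+(-H_{ij}J_{jk}+J_{ji}H_{kj}).
\end{align*}
These are \eqref{eq:dJ} and \eqref{eq:dH}.
\end{proof}

Every entry of $Q$, $J$ and $H$ is a polynomial divided by a product of factors $f$ and $fp_i$. These factors are nonzero at $x=0$, so the restrictions in the next lemma are defined.

\begin{lemma}\label{ineq}
For every $R\subseteq[n]$ and all $i,j,k,l\in R$:
\begin{enumerate}
\item[(a)] $\deg_RJ_{ik}\le0$;
\item[(b)] $\deg_R\big(H_{kl}(Q_{ik}-Q_{il})\big)\le0$;
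\item[(c)] $\deg_R\big(H_{ij}(J_{ik}-J_{jk})\big)\le\max\{\deg_RH_{ik},\deg_RH_{jk}\}$;
\item[(d)] $\deg_R\big(H_{ij}H_{kl}(Q_{ik}-Q_{il}-Q_{jk}+Q_{jl})\big)\le\max\{\deg_RH_{ik},\deg_RH_{il},\deg_RH_{jk},\deg_RH_{jl}\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Restriction to $R$ commutes with $\partial_j$ for $j\in R$. So by \eqref{eq:deg}, these derivatives do not increase $\deg_R$.

Part (a) now follows from \eqref{eq:dp}. For (b), use \eqref{eq:dJ} for $\partial_lJ_{ik}$. By (a), its left side and its three products of entries of $J$ have degree at most $0$. For (c), use \eqref{eq:dH}. Its left side and its last term have degree at most $\deg_RH_{ik}$, and its middle term has degree at most $\deg_RH_{jk}$.

For (d), put $\Delta_k=J_{ik}-J_{jk}$ and $\Delta_l=J_{il}-J_{jl}$. Subtract the formula \eqref{eq:dJ} for $\partial_lJ_{jk}$ from the one for $\partial_lJ_{ik}$. Since $J_{il}J_{ik}-J_{jl}J_{jk}=J_{il}\Delta_k+J_{jk}\Delta_l$, we obtain
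$$\partial_l\Delta_k=H_{kl}(Q_{ik}-Q_{il}-Q_{jk}+Q_{jl})+(J_{il}-J_{kl})\Delta_k+(J_{jk}-J_{lk})\Delta_l .$$
Together with (a), this shows that the first term on the right has degree at most $\max\{\deg_R\Delta_k,\deg_R\Delta_l\}$. Multiply by $H_{ij}$, and apply (c) to $H_{ij}\Delta_k$ and to $H_{ij}\Delta_l$.
\end{proof}

\subsection{The main argument}
\textbf{Strategy.} From here on, symbols without an argument again denote values at $x=0$. Consider the integer potential
$$\Psi=\deg g+\sum_{i=1}^n\deg(gp_i)+\sum_{e\in T}\hat h_e .$$
By Lemma~\ref{size}, $|\Psi|=O(n\Lambda)=O(n^4)$ at all times. So it suffices to show that every pass increases $\Psi$. Fix a pass, with its violated pair $\alpha,\alpha'$ and its set $R$, and suppose that $\Psi$ does not increase. We will deduce that the pair was not violated. All symbols refer to the state before the shift.

\subsection*{Phase 1}
We first see what it means that $\Psi$ does not increase. For each watched polynomial $\phi$, the shift changes the degree of its value at the origin from $\deg\phi(0)$ to $\deg_R\phi$, which is no smaller. So none of $\deg g$, $\deg(gp_i)$ and $\hat h_{ik}$ decreases, and neither does the weight of a maximum spanning tree. Hence the first $n+1$ terms of $\Psi$ and the weight of the tree are all unchanged. In particular,
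\begin{equation}\label{eq:den}
\deg_Rf(x)=\deg g,\qquad\deg_R\big(f(x)p_i(x)\big)=\deg(gp_i)\quad\text{for all }i.
\end{equation}

Let $i\ne k$. The least old weight $\hat h_e$ on the path of $T$ from $i$ to $k$ is $yz(i,k)+3\deg g$. The new weight of the pair $ik$ cannot exceed this number. Otherwise, exchanging $ik$ for that lightest edge would give a spanning tree whose new weight is larger than the old weight of $T$. The new weight of $ik$ is at least $\deg_R(f(x)^3H_{ik}(x))$. So by \eqref{eq:den},
\begin{equation}\label{eq:H}
\deg_RH_{ik}(x)\le yz(i,k)\quad\text{for all }i\ne k .
\end{equation}

\subsection*{Phase 2}
Next we transfer Lemma~\ref{ineq} to the origin. Let $\psi(x)$ be a polynomial divided by a product of factors $f(x)$ and $f(x)p_i(x)$. By \eqref{eq:den}, passing from the restriction to $R$ to the origin keeps the degree of the denominator. It cannot increase the degree of the numerator. So $\deg\psi(0)\le\deg_R\psi$.

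We apply this to the left sides in Lemma~\ref{ineq}, and we bound the right sides by \eqref{eq:H}. For indices in $R$ we obtain
\begin{align}
\deg J_{ik}&\le0,\label{eq:A}\\
h_e+\deg(Q_{ik}-Q_{il})&\le0&&\text{if }e=kl\in T,\label{eq:B}\\
\deg H_{ij}+\deg(J_{ik}-J_{jk})&\le\max\{yz(i,k),yz(j,k)\}&&\text{if }k\notin\{i,j\}.\label{eq:C}
\end{align}
If $\{i,j\}$ and $\{k,l\}$ are disjoint, we also obtain
\begin{equation}\label{eq:D}
\deg H_{ij}+\deg H_{kl}+\deg(Q_{ik}-Q_{il}-Q_{jk}+Q_{jl})\le\max_{i'\in\{i,j\},\,k'\in\{k,l\}}yz(i',k').
\end{equation}
Inequality \eqref{eq:B} uses \eqref{eq:real}. If $H_{kl}\neq0$, it is Lemma~\ref{ineq}(b). If $H_{kl}=0$, then $h_e\le-4\Lambda$, and it follows from Lemma~\ref{size}.

\subsection*{Phase 3}
Finally we check that $\deg G(v_\alpha,v_{\alpha'})\le yz(\alpha,\alpha')$. Up to symmetry there are five cases. All indices that occur in them belong to $R$.

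\begin{itemize}
\item \emph{Two lines $i$ and $k$.} The entry is $H_{ik}$. We have $\deg H_{ik}\le h_{ik}\le yz(i,k)$, because $T$ is a maximum spanning tree.

\item \emph{The node $*$ and a line $k$.} The entry is $t^yJ_{1k}$. By \eqref{eq:A}, its degree is at most $y=yz(*,k)$.

\item \emph{The node $*$ and an edge $e=kl$.} The entry is $t^{y+h_e}(Q_{1k}-Q_{1l})$. By \eqref{eq:B}, its degree is at most $y=yz(*,e)$.

\item \emph{An edge $e=ij$ and a line $k$.} The entry is $t^{h_e}(J_{ik}-J_{jk})$. By \eqref{eq:A}, its degree is at most $h_e$, which suffices if $yz(e,k)=h_e$.

Otherwise $y\le yz(e,k)<h_e$. Then $h_e=\deg H_{ij}$ by \eqref{eq:real}. Moreover $k\notin\{i,j\}$, and the least weight $yz(e,k)$ is attained on the tree path joining $e$ to $k$. Hence $yz(i,k)=yz(j,k)=yz(e,k)$, and \eqref{eq:C} gives the bound.

\item \emph{Two edges $e=ij$ and $e'=kl$.} The entry is $t^{h_e+h_{e'}}(Q_{ik}-Q_{il}-Q_{jk}+Q_{jl})$. Applying \eqref{eq:B} twice to $e'$ shows that its degree is at most $h_e$. By symmetry it is also at most $h_{e'}$. This suffices if $yz(e,e')=\min\{h_e,h_{e'}\}$.

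Otherwise $y\le yz(e,e')<\min\{h_e,h_{e'}\}$. Then $h_e=\deg H_{ij}$ and $h_{e'}=\deg H_{kl}$ by \eqref{eq:real}. The two edges are disjoint, and the least weight $yz(e,e')$ is attained on the tree path joining them. Hence all four numbers on the right side of \eqref{eq:D} equal $yz(e,e')$, and \eqref{eq:D} gives the bound.
\end{itemize}

In every case the pair $\alpha,\alpha'$ is not violated, which is a contradiction. So each pass increases $\Psi$ by at least $1$, and \textsf{Search} stops after $O(n^4)$ passes. This proves Lemma~\ref{bottleneck}.\qed

\end{document}
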